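\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Prob}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\nb}{\nu_{\mathrm{bif}}}
\newcommand{\proof}{\noindent{\em Proof.}\ }
\newcommand{\qed}{\hfill$\square$\medskip}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Distribution of the roots of Alexander and Jones polynomials of random braids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A random walk on a braid group produces a sequence of links. We prove that the roots of their Alexander polynomials, and those of their Jones polynomials, almost surely equidistribute a bifurcation measure. For positive $3$-braids this was conjectured by Dunfield and Tiozzo. We also show that their lower bound $(5-\sqrt5)/4$ for the proportion of roots on the unit circle, which appeared to be sharp, is not.
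\end{abstract}

\noindent Math Subject Class: 57K14; 60B15; 37H15; 31A05

\section{Introduction}

Fix $m\ge3$ and a finitely supported probability measure $\mu$ on the braid group $B_m$ whose support generates $B_m$ as a group. Let $g_1,g_2,\dots$ be independent with law $\mu$ and set $w_n:=g_1\cdots g_n$. We call the walk \emph{positive} when $\mu$ is uniform on the Artin generators $\sigma_1,\dots,\sigma_{m-1}$. The closure of $w_n$ is a link, and one may ask where the roots of its Alexander polynomial $\Delta_{w_n}$ lie when $n$ is large.

Following an observation of Dehornoy \cite{De}, Dunfield and Tiozzo \cite{DT} studied this question for the positive walk on $B_3$. They attached a bifurcation measure to the Burau representation, conjectured that it is the limit distribution of the roots, and proved this on part of the plane. They also showed that asymptotically at least $(5-\sqrt5)/4\simeq69.1\%$ of the roots lie on the unit circle, a bound which their experiments indicated to be sharp. We prove the conjecture, for every $m$ and every $\mu$, and we show that the bound is not sharp.

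\medskip

The first part of the paper deals with arbitrary walks. Up to a fixed factor, $\Delta_w(t)$ is the product of the numbers $1-\rho$, where $\rho$ runs over the eigenvalues of the reduced Burau matrix $\beta_t(w)$. Its roots are thus the parameters at which $w$ has a multiplier equal to $1$. Bassanelli and Berteloot \cite{BB} met the same situation with polynomials having a neutral cycle, and we follow their scheme. The potentials $L_n$ of the divisors are hard to estimate, since multipliers may come very close to the prescribed value. One therefore bounds them from above by functions $L_n^+$ which ignore this difficulty and converge to a Lyapunov function $L$. By compactness of subharmonic functions, it is then enough to show that nothing is lost on a large enough set of good parameters.

In \cite{BB} the good parameters come from hyperbolicity. Here a Lyapunov exponent might vanish on an open set, and the good parameters will be Diophantine ones. We obtain the following result.

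\begin{theo}\label{main}
Let $\lambda_1(t)\ge\dots\ge\lambda_{m-1}(t)$ be the Lyapunov exponents of $\beta_t(w_n)$ and let $\nb:=dd^c\sum_j\max(\lambda_j,0)$. Then $\nb$ is a finite nonzero measure on $\C^*$ and, almost surely,
$$\frac1n\sum_{\Delta_{w_n}(z)=0}\delta_z\longrightarrow\nb$$
against bounded continuous functions on $\C^*$. For the positive walk, $\nb$ is a compactly supported probability measure.

The same convergence holds for the roots of the Jones polynomials, towards a finite nonzero measure defined by the Lyapunov exponents of the Temperley--Lieb representations.
\end{theo}

Roots are always taken in $\C^*$ and counted with multiplicity, and $dd^c\ln|t|=\delta_0$. For the positive walk on $B_3$ the potential is $\max(0,\lambda_1(t),\ln|t|)$, and $\nb$ is the measure of \cite{DT}.

\medskip

In the second part we specialize to that walk.

\begin{theo}\label{circle}
For the positive walk on $B_3$ there is $\eta>0$ such that, almost surely,
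$$\liminf_n\frac1n\,\#\{z:\ \Delta_{w_n}(z)=0,\ |z|=1\}\ \ge\ \frac{5-\sqrt5}{4}+\eta.$$
In particular the unit circle has $\nb$-measure larger than $(5-\sqrt5)/4$.
\end{theo}

Along an arc of the circle, the roots are detected by the turning of an angle. The number $(5-\sqrt5)/4$ accounts for the net turning only. Certain rare subwords make the angle turn backwards, and we show that a positive proportion of them produce additional roots. The proof does not determine the exact proportion of roots on the circle.

\medskip

Bifurcation currents for random products of matrices were introduced by Deroin and Dujardin \cite{DD}, who proved equidistribution theorems for non-elementary families in $PSL_2(\C)$, where the Lyapunov exponent is positive. Roots of Jones polynomials along deterministic twist families are studied in \cite{CK}. In Section \ref{general}, the passage from exact vanishing to small values is modelled on Bourgain and Gamburd \cite{BG}, and the Diophantine estimate for almost every parameter on Kaloshin and Rodnianski \cite{KR}. Section \ref{three} borrows from the multiscale analysis of Anderson localization, and from the description by Gorodetski and Kleptsyn \cite{GK} of monotone families of random products. Our family is not monotone, which is the reason for Theorem \ref{circle}.

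\section{Some tools}

\subsection{Link polynomials as traces}

Let $\ex:B_m\to\Z$ be the exponent sum. By a \emph{Hecke representation} we mean a homomorphism $\pi:B_m\to GL_r(\Z[t^{\pm1}])$ which is absolutely irreducible over $\Q(t)$ and satisfies
$$(\pi(\sigma_1)-1)(\pi(\sigma_1)+t)=0.$$
Those of dimension one are $1$ and $(-t)^{\ex}$. If $r\ge2$ then $\pi(\sigma_1)$ is not scalar, because the $\sigma_i$ are conjugate. It then has both eigenvalues $1$ and $-t$.

An \emph{admissible trace} is a finite sum
$$p_w(t)=\sum_jc_j(t)\tr\pi_j(w),\qquad c_j\in\Z[t^{\pm1}]\setminus\{0\},$$
where the $\pi_j$ are pairwise non-isomorphic Hecke representations, not all of dimension one. The following formulas are classical. See \cite{Jo,KT}, and \cite{Ma} for the integral forms of the representations.

\begin{theo}\label{traces}
Let $\Delta_w$ and $V_w$ be the Alexander and Jones polynomials of the closure of $w$. Up to factors $\pm t^{k/2}$,
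\begin{align*}
(1+t+\dots+t^{m-1})\,\Delta_w&=\det(I-\beta(w))=\sum_{j=0}^{m-1}(-1)^j\tr\wedge^j\beta(w),\\
(1+t)\,V_w&=\sum_{0\le j\le m/2}(t^j+\dots+t^{m-j})\tr\tau_j(w),
\end{align*}
where $\tau_j$ is the Temperley--Lieb representation indexed by the partition $(m-j,j)$. Both sums are admissible traces, and both involve the trivial representation.
\end{theo}

\subsection{Lyapunov exponents and bifurcation measure}

Set $\bar e:=\E\ex(g_1)$. Let $\pi$ be a Hecke representation of dimension $r$ and let $t\in\C^*$. By the Furstenberg--Kesten theorem, $\frac1n\ln\|\pi_t(w_n)\|$ converges almost surely to a constant $\Lambda_\pi(t)$. If $\det\pi(\sigma_1)=(-t)^a$ then
\begin{equation}\label{det}
\Lambda_\pi(t)\ge\frac ar\,\bar e\ln|t|,
\end{equation}
with equality when $r=1$. The function $\Lambda_\pi$ is subharmonic, being the decreasing limit of $2^{-k}\E\ln\|\pi_t(w_{2^k})\|$.

The \emph{Lyapunov function} of an admissible trace is $L:=\max_j\Lambda_{\pi_j}$, and its \emph{bifurcation measure} is $dd^cL$. Since $\Lambda_{\wedge^j\beta}=\lambda_1+\dots+\lambda_j$, the Alexander polynomial has $L=\sum_j\max(\lambda_j,0)$.

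We need Furstenberg's theorem in the following form \cite{Fu}, \cite[Part A, Chapter III]{BL}.

\begin{theo}\label{furst}
Let $(M_n)$ be independent and identically distributed, with finitely many values in $SL_r(\R)$ or $SL_r(\C)$. Assume that these values generate an irreducible group which preserves no probability measure on the projective space. Then the top Lyapunov exponent is positive, and $\frac1n\E\ln\|M_n\cdots M_1v\|$ converges to it uniformly over unit vectors $v$.
\end{theo}

\subsection{Potential theoretic tools}

The compactness statement below is \cite[Theorem 4.1.9]{Ho}.

\begin{theo}\label{compact}
A sequence of subharmonic functions on a domain, locally uniformly bounded from above, either tends to $-\infty$ locally uniformly or has a subsequence which converges in $L^1_{loc}$ to a subharmonic function.
\end{theo}

We also record two elementary facts about zeros.

\begin{lem}\label{zeros}
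\begin{itemize}
\item[1-] If $P\in\Z[t]$ is nonzero, of degree at most $N$, and $0<\delta<1$, then $\{|P|\le\delta\}$ has area at most $\pi N\delta^{2/N}$.
\item[2-] Let $F\not\equiv0$ be real-analytic near $[x_0,x_q]$. If $x_0<\dots<x_q$ and $(-1)^iF(x_i)\ge0$ for all $i$, then $F$ has at least $q$ zeros in $[x_0,x_q]$, counted with multiplicity.
\end{itemize}
\end{lem}

\proof 1- The leading coefficient has modulus at least $1$, so every point of the set is within $\delta^{1/N}$ of a root.

2- Take a real polynomial $h$ with $(-1)^ih(x_i)>0$. For $\epsilon>0$ the function $F+\epsilon h$ has at least $q$ zeros in the interval. Let $\epsilon\to0$ and apply Hurwitz's theorem.\qed

\section{Distribution of roots for general traces}\label{general}

In this section $p$ is any admissible trace and $L$ is its Lyapunov function. We compare the two sequences
$$L_n(t):=\frac1n\ln|p_{w_n}(t)|,\qquad L_n^+(t):=\frac1n\ln\max_j\|\pi_{j,t}(w_n)\|.$$

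\begin{theo}\label{gen}
Almost surely, $p_{w_n}\not\equiv0$ for large $n$, and:
\begin{itemize}
\item[1-] $L_n^+$ converges to $L$ almost everywhere on $\C^*$;
\item[2-] $L_n$ converges to $L$ almost everywhere and in $L^1_{loc}(\C^*)$;
\item[3-] $dd^cL$ is finite, and $\frac1n\sum_{p_{w_n}(z)=0}\delta_z$ converges to it against bounded continuous functions on $\C^*$.
\end{itemize}
\end{theo}

Number the representations of dimension at least two as $\pi_1,\dots,\pi_s$, with dimensions $r_1,\dots,r_s$, and put $D:=\sum r_j^2$. We regard $\Pi(w):=(\pi_1(w),\dots,\pi_s(w))$ as a vector of $\Z[t^{\pm1}]^D$. The proof rests on the next proposition. Estimates of this kind are known for Zariski dense random walks (see \cite{Ao,Br}), and we include a proof of the version we need.

\begin{prop}\label{escape}
There are $c,C>0$ such that, for every affine hyperplane $H$ of $\Q(t)^D$, every $e\in\Z$ and every $k\ge1$,
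$$\Prob\big(\ex(w_k)=e,\ \Pi(w_k)\in H\big)\le C\exp(-ck).$$
\end{prop}

We embed $\Q(t)$ in $\C$ by sending $t$ to a transcendental number $t_0$ with $|t_0|\ne1$. Choose $u$ with $u^N=-t_0$, where $N:=\prod r_j$. There are integers $a_j$ such that $\hat\pi_j(w):=u^{-a_j\ex(w)}\pi_j(w)$ has determinant $1$. The eigenvalues of $\hat\pi_j(\sigma_1)$ are $u^{-a_j}$ and $u^{N-a_j}$. An isomorphism $\hat\pi_i\simeq\hat\pi_j$ would force $a_i=a_j$ and then $\pi_i\simeq\pi_j$. So the $\hat\pi_j$ are pairwise non-isomorphic.

Let $G$ be the Zariski closure of the image of $B_m$ in $\prod SL_{r_j}(\C)$. The image of $\sigma_i$ is the value at $u$ of an algebraic homomorphism $\C^*\to\prod SL_{r_j}(\C)$. As $u$ is not a root of unity, the whole image of this homomorphism lies in $G$. Thus $G$ is generated by connected subgroups, and it is connected. It is reductive because it has a faithful completely reducible representation, and its centre is finite by Schur's lemma. Hence $G$ is semisimple.

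\begin{lem}\label{atoms}
Let $V$ be a nontrivial irreducible representation of $G$. Then $B_m$ preserves no probability measure on $\mathbf P(V)$. Moreover there are $c,C>0$ such that $\Prob(w_kx=y)\le Ce^{-ck}$ for all $x,y\in\mathbf P(V)$.
\end{lem}

\proof The generator $\sigma_1$ is diagonalizable on $V$, its eigenvalues are powers of $u$, and it is not scalar. Distinct eigenvalues have distinct moduli. By Poincar\'e recurrence, an invariant probability is therefore supported on the union of the eigenspaces of $\sigma_1$. The Zariski closure of its support is $G$-invariant, and so is each irreducible component, since $G$ is connected. Such a component spans a proper invariant subspace, which is impossible.

For the second assertion we use an argument of Derriennic and Guivarc'h \cite{DG}. Let $T:=\sum\mu(g)g$ act on $\ell^2(\mathbf P(V))$, for the counting measure. As $\Prob(w_kx=y)\le\|T^k\|$, it suffices to see that $T$ has spectral radius less than $1$. Otherwise there are a number $z$ of modulus $1$ and unit vectors $\xi_i$ with $\|T\xi_i-z\xi_i\|\to0$. Then $\sum\mu(g)\operatorname{Re}\langle g\xi_i,z\xi_i\rangle\to1$, so $\|g\xi_i-z\xi_i\|\to0$ for every $g$ in the support of $\mu$. Any weak limit of the probabilities $|\xi_i|^2$ is then invariant, a contradiction.\qed

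\noindent{\em Proof of Proposition \ref{escape}.}
Let $G$ act on $U:=\bigoplus_j\operatorname{End}(\C^{r_j})\oplus\C$, by left multiplication on the first summands and trivially on the last. The orbit of $x:=(I,\dots,I,1)$ spans $U$, because the $\hat\pi_j$ and the trivial representation are irreducible and pairwise non-isomorphic. The event in the statement implies that $w_kx$ lies in a linear hyperplane of $U$ which depends only on $H$ and $e$. It is thus enough to prove, for $j<\dim U$, the exponential decay of
$$P_j(k):=\sup_{\dim W\le j}\Prob(w_kx\in W).$$
We argue by induction on $j$, starting from $P_0=0$.

Let $W$ have dimension $j$. If $W$ is invariant then $x\notin W$ and the probability is zero. Otherwise the Pl\"ucker vector of $W$ has a nonzero component in some nontrivial irreducible summand of $\wedge^jU$. The same holds for its translates, so Lemma \ref{atoms} gives
\begin{equation}\label{grass}
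\Prob(w_l^{-1}W=W')\le Ce^{-cl}\quad\text{for every }W',
\end{equation}
with constants independent of $W$.

Put $\delta:=3P_{j-1}(k)^{1/2}+e^{-ck/2}$. We may assume $\delta\le1$. Suppose that $M:=\lceil2/\delta\rceil\le3/\delta$ distinct subspaces $W'$ of dimension $j$ satisfy $\Prob(w_kx\in W')\ge\delta$. Their pairwise intersections have smaller dimension, so inclusion--exclusion yields
$$1\ge M\delta-\tfrac12M^2P_{j-1}(k)\ge\tfrac32.$$
There are therefore fewer than $3/\delta$ such subspaces. Write $w_{l+k}=w_lh$, where $h$ is independent of $w_l$ and distributed as $w_k$. Conditioning on $w_l$ and using (\ref{grass}), we get
$$\Prob(w_{l+k}x\in W)\le\delta+3C\delta^{-1}e^{-cl}.$$
The choices $l=k$ and $l=k+1$ complete the induction.\qed

\noindent{\em Proof of Theorem \ref{gen}.}
The first assertion follows from the Furstenberg--Kesten and Fubini theorems. On every compact subset of $\C^*$ we have $L_n\le L_n^++C/n$ and $L_n^+\le C$. Hence, almost surely, $\limsup L_n\le L$ almost everywhere, and the issue is the opposite inequality.

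\medskip
\noindent$\bullet$ {\it The good parameters.} Let $\Sigma_k$ be the support of the law of $w_k$. For $\mathbf h=(h_0,\dots,h_D)\in\Sigma_k^{D+1}$ put
$$\delta_{\mathbf h}:=\det\big(\Pi(h_1)-\Pi(h_0),\dots,\Pi(h_D)-\Pi(h_0)\big)\in\Z[t^{\pm1}].$$
There are at most $e^{Ck}$ such tuples, and $t^{Ck}\delta_{\mathbf h}$ is a polynomial of degree at most $2Ck$, for a suitable integer $C$. By Lemma \ref{zeros}, the set of $t$ where some nonzero $t^{Ck}\delta_{\mathbf h}$ has modulus at most $\exp(-k^{5/2})$ has area $O(\exp(-ck^{3/2}))$. This is summable. So for almost every $t$ and all $k\ge k(t)$,
\begin{equation}\label{dioph}
\delta_{\mathbf h}\ne0\quad\Longrightarrow\quad|\delta_{\mathbf h}(t)|\ge\exp(-2k^{5/2})\qquad(\mathbf h\in\Sigma_k^{D+1}).
\end{equation}
Call $t$ \emph{good} if, in addition, $|t|\ne1$ and no $c_j$ vanishes at $t$.

\medskip
\noindent$\bullet$ {\it The lower bound at a good parameter.} Fix a good $t$. Let $k:=\lfloor n^{1/4}\rfloor$ and write $w_n=gh$ with $g=w_{n-k}$. We condition on $g$ and fix an integer $e$. When $\ex(h)=e$ we have
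$$p_{gh}(t)=b+\ell(\Pi(h)(t)).$$
Here $b$ is the contribution of the one-dimensional representations, which depends only on $\ex(g)+e$, and $\ell(X):=\sum_{j=1}^sc_j(t)\tr(\pi_{j,t}(g)X_j)$. The norm of $\ell$ is comparable to $\max_{1\le j\le s}\|\pi_{j,t}(g)\|$. Consider
$$S:=\big\{h\in\Sigma_k:\ \ex(h)=e,\ \ |p_{gh}(t)|<\exp(-k^3)\max(|b|,\|\ell\|)\big\}.$$

Suppose that $\delta_{\mathbf h}\ne0$ for some $\mathbf h\in S^{D+1}$. We have $\ell(\Pi(h_i)-\Pi(h_0))=p_{gh_i}-p_{gh_0}$ at $t$, and the entries of $\Pi(h_i)(t)$ are bounded by $e^{Ck}$. Cramer's rule and (\ref{dioph}) bound $\|\ell\|$, and then $|b|\le|p_{gh_0}(t)|+e^{Ck}\|\ell\|$, by
$$\exp(Ck+2k^{5/2})\max_i|p_{gh_i}(t)|.$$
For large $k$ this contradicts the definition of $S$. So $\Pi(S)$ lies in an affine hyperplane of $\Q(t)^D$, and Proposition \ref{escape} gives $\Prob(h\in S)\le C\exp(-ck)$.

Only $O(k)$ values of $e$ occur, and $k\exp(-ck)$ is summable in $n$. Since $k^3=o(n)$, the Borel--Cantelli lemma shows that almost surely
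\begin{equation}\label{lower}
L_n(t)\ge\frac1n\ln\max\Big(|b_n|,\ \max_{1\le j\le s}\|\pi_{j,t}(w_{n-k})\|\Big)-o(1),
\end{equation}
where $b_n$ is the contribution of the one-dimensional representations to $p_{w_n}(t)$. Thus $\liminf L_n(t)\ge\Lambda_{\pi_j}(t)$ for $1\le j\le s$.

It remains to consider the one-dimensional representations, if any occur. If $\bar e=0$, their exponents vanish and are at most $\Lambda_{\pi_1}(t)$ by (\ref{det}). If $\bar e\ne0$, the exponents $0$ and $\bar e\ln|t|$ are distinct, so $\frac1n\ln|b_n|$ tends to the largest one that occurs. In both cases (\ref{lower}) gives $\liminf L_n(t)\ge L(t)$.

\medskip
\noindent$\bullet$ {\it Convergence in $L^1_{loc}$.} By Fubini's theorem, almost surely $L_n\to L$ almost everywhere. In particular $p_{w_n}\not\equiv0$ for large $n$, and no subsequence of $(L_n)$ tends to $-\infty$. Every limit value in $L^1_{loc}$ equals $L$ almost everywhere, so Theorem \ref{compact} gives the second assertion.

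\medskip
\noindent$\bullet$ {\it Convergence of the roots.} Taking $dd^c$ gives convergence against compactly supported functions. The Laurent polynomial $p_{w_n}$ has $O(n)$ roots, its extreme coefficients are nonzero integers, and $|p_{w_n}|\le e^{Cn}$ on the unit circle. Jensen's formula yields $\sum_{p_{w_n}(z)=0}\big|\ln|z|\big|\le2Cn$. Hence no mass escapes to $0$ or $\infty$.\qed

\begin{rem}
Circular means of subharmonic functions on $\C^*$ are convex in the logarithm of the radius. The second assertion therefore also shows that $\frac1n$ times the logarithmic Mahler measure of $p_{w_n}$ tends almost surely to the mean of $L$ on the unit circle.
\end{rem}

\noindent{\em Proof of Theorem \ref{main}.}
The convergence follows from Theorems \ref{traces} and \ref{gen}.

Let us check that $dd^cL\ne0$. We have $L\ge0$ because the trivial representation occurs. We have $L(1)=0$ because at $t=1$ all the representations factor through the symmetric group. If $L$ were harmonic it would thus vanish identically. Choose the number $t_0$ above with $\bar e\ln|t_0|\ge0$. By Lemma \ref{atoms} and Theorem \ref{furst} applied to $\hat\pi_1$, the inequality (\ref{det}) is strict for $\pi_1$ at $t_0$. So $L(t_0)>0$.

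Assume now that the walk is positive. Once every generator has appeared, the closure of $w_n$ is fibred and $\Delta_{w_n}$ has $n-m+1$ roots. So $\nb$ has mass $1$. The matrices $\beta_t(\sigma_i)$ are polynomial in $t$, and the full twist, a positive word of length $l=m(m-1)$, is sent to $t^mI$. Hence $\lambda_1(t)\le\frac1l\E\ln\|\beta_t(w_l)\|<0$ for small $t$, and $L$ vanishes near $0$. As the roots of $\Delta_w$ are symmetric under $t\mapsto1/t$, the support of $\nb$ is compact.\qed

\section{Distribution of roots on the unit circle for positive $3$-braids}\label{three}

From now on $m=3$ and the walk is positive. We regard $w_n$ as a word in the letters $\sigma_1,\sigma_2$.

\subsection{The Burau representation along the circle}

We have
$$\beta_t(\sigma_1)=\begin{pmatrix}-t&1\\0&1\end{pmatrix},\qquad\beta_t(\sigma_2)=\begin{pmatrix}1&0\\t&-t\end{pmatrix}.$$
Put $t=-e^{i\alpha}$. The matrices $e^{-i\alpha/2}\beta_t(\sigma_i)$ have determinant $1$ and trace $2\cos(\alpha/2)$, and their product has trace $1$. By Fricke's identities, these data determine the trace $T_w(\alpha)$ of any word $w$ in the two matrices, and $T_w$ is real. If $w$ has length $n$ then
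$$\det(I-\beta_t(w))=-e^{in\alpha/2}F_w(\alpha),\qquad F_w(\alpha):=T_w(\alpha)-2\cos(n\alpha/2).$$
So we have to count the real zeros of $F_{w_n}$, which almost surely is not identically zero for large $n$.

For $\pi/3\le\alpha\le5\pi/3$, the three traces are realized in $SU(2)$ by the quaternions $\cos(\alpha/2)+\sin(\alpha/2)q_i$, where $q_1,q_2$ are imaginary units with scalar product $\cos\alpha/(1-\cos\alpha)$. Thus $|T_w|\le2$. Applying Lemma \ref{zeros} at the multiples of $2\pi/n$, we recover from \cite{DT} that
\begin{equation}\label{twothirds}
F_w\text{ has at least }\tfrac23n-2\text{ zeros in }[\pi/3,5\pi/3].
\end{equation}

For $0<\alpha\le\pi/3$ they are realized in $SL_2(\R)$. Write $R(\phi)$ for the rotation of angle $\phi$, define $\kappa\ge1$ by $\kappa+\kappa^{-1}=\cos\alpha/\sin^2(\alpha/2)$, and set
$$A_\alpha(\sigma_1):=R(\alpha/2),\qquad A_\alpha(\sigma_2):=\begin{pmatrix}\cos(\alpha/2)&-\kappa\sin(\alpha/2)\\ \kappa^{-1}\sin(\alpha/2)&\cos(\alpha/2)\end{pmatrix}.$$
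We extend $A_\alpha$ multiplicatively to words. The matrix $A_\alpha(\sigma_1^2\sigma_2)$ has trace zero, so its square is $-I$. Hence $A_\alpha(\sigma_2\sigma_1^2\sigma_2)=-R(-\alpha)$ and, for even $k$,
\begin{equation}\label{block}
A_\alpha(b_k)=R(-k\alpha),\qquad b_k:=(\sigma_2\sigma_1^2\sigma_2)^k.
\end{equation}

An element of the universal cover of $SL_2(\R)$ has a polar decomposition $\tilde R(\phi)S$, with $\phi\in\R$ and $S$ symmetric positive. Its trace is $\cos\phi\cdot\tr S$, and $\tr S\ge2$. We call $\phi$ its \emph{angle} and $\lfloor\phi/\pi+1/2\rfloor$ its \emph{index}. The index is locally constant where the trace does not vanish, so it is invariant under conjugation there.

We lift the two generators continuously in $\alpha$, in such a way that both lifts equal $\tilde R(\pi/6)$ at $\alpha=\pi/3$. Let $\phi_w(\alpha)$ be the angle of the resulting lift of $A_\alpha(w)$. An interval $[a,a']\subset(0,\pi/3)$ is \emph{backward} for $w$ if $|T_w|>2$ at both ends and the index at $a'$ is smaller than the index at $a$. This property is unchanged by a cyclic permutation of the letters of $w$.

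\begin{prop}\label{count}
Let $N_n$ be the largest number of backward intervals for $w_n$ with disjoint interiors. Almost surely, $\Delta_{w_n}$ has at least $\frac{5-\sqrt5}4n+4N_n-o(n)$ roots on the unit circle.
\end{prop}

\proof As $\alpha\to0$, after conjugation by a positive diagonal matrix, the generators tend to
$$\begin{pmatrix}1&0\\1&1\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}1&-1\\0&1\end{pmatrix},$$
and their lifts tend to the lifts which have fixed directions. Let $\varrho(w)$ be the translation number of the corresponding lift of $w$, counted in half-turns. Translation numbers are continuous and invariant under conjugation, and they differ from $\phi/\pi$ by at most $1$. So $\phi_w(\alpha_0)/\pi=\varrho(w)+O(1)$ when $\alpha_0$ is small enough, depending on $w$. On the other hand $\phi_{w_n}(\pi/3)=n\pi/6$.

Mark the points $\alpha_0$ and $\pi/3$ and the ends of the $N_n$ backward intervals. The total variation of the index along the marked points is at least $n/6-\varrho(w_n)+2N_n-O(1)$. Between two consecutive marked points, $\phi_{w_n}$ takes successively the values $j\pi$ for all integers $j$ strictly between the two indices. At such a point $(-1)^jF_{w_n}\ge0$, and the same holds at an end of a backward interval where the index is $j$. By Lemma \ref{zeros}, $F_{w_n}$ has at least $n/6-\varrho(w_n)+2N_n-O(1)$ zeros in $(0,\pi/3)$. Adding the complex conjugate roots and (\ref{twothirds}), we find at least
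$$n-2\varrho(w_n)+4N_n-O(1)$$
roots on the circle. It remains to see that $\varrho(w_n)/n\to(\sqrt5-1)/8$. This is equivalent to the computation of the signature drift in \cite{DT}, which relies on \cite{GG}. We give a direct verification; for stationary measures of this type see \cite{MM}.

Since $\varrho$ is additive up to a bounded error, $\varrho(w_n)/n$ converges almost surely to a constant. This constant is the probability that one step carries a direction across the vertical, when the direction has a stationary law. On slopes, the generators act by $f(z)=z+1$ and by $\jmath f\jmath(z)=z/(1-z)$, where $\jmath(z)=-1/z$. A crossing occurs exactly when the second one is applied to a slope $z>1$.

Let $h(z)=z/(1+z)$ and $q=(\sqrt5-1)/2$. Let $\theta$ be the atomless probability on $(0,\infty)$ satisfying $\theta=qf_*\theta+(1-q)h_*\theta$, that is, the law of a number with independent Stern--Brocot digits. From $f\jmath f=h$, $f\jmath h=\jmath$ and $q^2+q=1$ we get
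$$f_*(\theta+\jmath_*\theta)=f_*\theta+qh_*\theta+(1-q)\jmath_*\theta=(1+q)\theta+(1-q)\jmath_*\theta.$$
Averaging this identity with its image by $\jmath$ shows that $\frac12(\theta+\jmath_*\theta)$ is stationary. This measure gives mass $q/2$ to $\{z>1\}$, so the constant is $q/4$.\qed

\subsection{The behaviour of the expanded directions}

For nonzero vectors of $\R^2$, let $\dist$ be the absolute value of the sine of their angle. For $M\in SL_2(\R)$ and unit vectors $v,v'$,
\begin{equation}\label{proj}
\dist(Mv,Mv')=\frac{\dist(v,v')}{\|Mv\|\,\|Mv'\|}.
\end{equation}

\begin{lem}\label{ld}
There are a compact interval $J\subset(0,\pi/3)$ and constants $K\ge\gamma>0$, $c,C>0$ with the following properties. For every word $w$ of length $s$, the matrices $A_\alpha(w)^{\pm1}$ and their $\alpha$-derivatives have norm at most $e^{Ks}$ on $J$. Moreover, for all unit vectors $v,y$ and either sign:
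\begin{itemize}
\item[1-] $\Prob(\|A_\alpha(w_s)^{\pm1}v\|\le e^{2\gamma s})\le Ce^{-cs}$ for $\alpha\in J$;
\item[2-] if $I\subset J$ is an interval of length at most $e^{-6Kl}$ and $s\ge l\ge1$, then
$$\Prob\big(\min_{\alpha\in I}\|A_\alpha(w_s)^{\pm1}v\|<e^{\gamma s}\big)\le Cse^{-cl};$$
\item[3-] $\Prob\big(\dist(A_\alpha(w_r)v,y)\le e^{-Ks}\big)\le Ce^{-cs}$ for $\alpha\in J$ and $1\le s\le r$.
\end{itemize}
\end{lem}

\proof 1- Take $\alpha_*\in(0,\pi/3)$ with $\alpha_*/\pi$ irrational. The only probability on directions preserved by $A_{\alpha_*}(\sigma_1)$ is the uniform one, and $A_{\alpha_*}(\sigma_2)$ does not preserve it. By Theorem \ref{furst} there are $l_0$ and $\gamma>0$ such that $\E\ln\|A_\alpha(w_{l_0})^{\pm1}v\|>3\gamma l_0$ for $\alpha=\alpha_*$ and all unit vectors $v$. This persists on a compact neighbourhood $J$ of $\alpha_*$, on which the constant $K$ clearly exists. Azuma's inequality, applied to blocks of length $l_0$, gives the estimate.

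2- We may assume that $l$ is large. Cut the product into blocks $M_1(\alpha),M_2(\alpha),\dots$ of lengths $l_i\in[l,2l]$, numbered in the order in which they act on $v$. Fix $a\in I$ and let $v_i$ be the unit vector along $M_i(a)\cdots M_1(a)v$, with $v_0=v$. By the first assertion and independence, outside an event of probability $Cse^{-cl}$ we have $\|M_i(a)v_{i-1}\|\ge e^{2\gamma l_i}$ for all $i$.

Let $\delta:=e^{-3Kl}$, let $\alpha\in I$, and let $v'$ be a unit vector with $\dist(v',v_{i-1})\le\delta$. Up to the sign of $v'$,
$$\|M_i(\alpha)v'-M_i(a)v_{i-1}\|\le2\delta e^{2Kl}+e^{-4Kl}\le1.$$
Hence $\|M_i(\alpha)v'\|\ge e^{\gamma l_i}$, and this applies in particular to $v'=v_{i-1}$. By (\ref{proj}),
$$\dist(M_i(\alpha)v',v_i)\le\delta e^{-2\gamma l}+e^{-4Kl}\le\delta.$$
By induction, each block expands the orbit of $v$ at the parameter $\alpha$ by at least $e^{\gamma l_i}$.

3- Let $M:=A_\alpha(w_s)$ and let $x$ be the unit vector along $A_\alpha(w_r)v$. The direction of $M^{-1}x$ is independent of $M$. By the first assertion, outside an event of probability $Ce^{-cs}$ we have both $\|M^{-1}x\|\le1$ and $\|M^{-1}y\|>3$. As $\|M^{-1}\|\le e^{Ks}$, this forces $\dist(x,y)>e^{-Ks}$.\qed

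\subsection{Proof of the lower bound}

By Proposition \ref{count}, we have to show that $\liminf N_n/n$ is almost surely at least a positive constant. The assertion on $\nb$ then follows from Theorem \ref{main}, the circle being closed.

\medskip
\noindent{\bf Sketch of proof.} Consider an occurrence of $b_k$ in the word. The letters on its right determine an expanded direction, and those on its left a contracted direction. If $k$ is large, (\ref{block}) forces the first direction to cross the second one backwards as $\alpha$ increases. We follow this crossing through nested intervals while revealing more and more letters. With positive probability it survives at all scales, and after $O(\ln n)$ letters it gives a backward interval for the whole word. Distant occurrences rarely select the same interval.

\medskip
\noindent{\bf Proof of Theorem \ref{circle}.} Let $(x_i)_{i\ge1}$ and $(y_i)_{i\ge1}$ be independent sequences of independent uniform letters, placed around the block as $\cdots y_2y_1\,b_k\,x_1x_2\cdots$. Fix a unit vector $v$ and set
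$$X_r:=A_\alpha(x_1\cdots x_r)v,\qquad Y_r:=A_\alpha(y_r\cdots y_1)^{-1}v,$$
$$\psi_r(\alpha):=\arg X_r-\arg Y_r-k\alpha\ \in\R/\pi\Z.$$
We write $|\psi|$ for the distance to $0$ in $\R/\pi\Z$. Since $|\det(X_s,X_{s+1})|\le e^K$,
\begin{equation}\label{step}
\dist(X_s,X_{s+1})\le\frac{e^K}{\|X_s\|\,\|X_{s+1}\|},
\end{equation}
and likewise for $Y$. Conditioning on $Y_r$ and using the third assertion of Lemma \ref{ld}, we find $c_1>0$ such that
\begin{equation}\label{margin}
\Prob\big(|\psi_r(\alpha)|\le e^{-\gamma r/2}\big)\le Ce^{-c_1r}\qquad(\alpha\in J),
\end{equation}
with constants independent of $k$.

Fix $0<\epsilon<\min(c_1,K)$ and an integer $Q\ge2(K+\gamma)/\gamma$. Let $r_j:=Q^jr_0$, where $r_0$ is to be chosen. Let $\mathcal D_j$ be the set of closed dyadic intervals of length $2^{-\lceil\epsilon r_j\rceil}$ contained in $J$. This length is at most $e^{-6Kl_j}$, where $l_j:=\lfloor\epsilon r_j/9K\rfloor$.

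An interval $[a,a']$ is an \emph{$r$-descent} if some continuous real lift of $\psi_r$ is positive at $a$ and negative at $a'$. Fix $I_0\in\mathcal D_0$. For $j\ge1$, let $I_j$ be the leftmost interval of $\mathcal D_j$ which is contained in $I_{j-1}$ and is an $r_j$-descent, if there is one. Let $\mathcal M_j$ be the event that $|\psi_{r_j}|>e^{-\gamma r_j/2}$ at the ends of all intervals of $\mathcal D_j$. Both $I_j$ and $\mathcal M_j$ depend only on the first $r_j$ letters of the two sequences.

The argument uses three facts, whose proofs are postponed.

\medskip
\noindent{\bf Fact 1} {\it One can choose $r_0$ and an even $k$ so that, with positive probability, $I_j$ is defined and $\mathcal M_j$ holds for every $j\ge1$.}

\medskip
\noindent{\bf Fact 2} {\it There are $c,C>0$ such that $\Prob(I_j=I)\le Ce^{-cr_j}$ for all $j\ge1$ and $I\in\mathcal D_j$.}

\medskip
\noindent{\bf Fact 3} {\it Let $H$ be a large constant and let $j(n)$ be the least $j\ge1$ with $r_{j-1}\ge H\ln n$. Let $z$ be a uniform word of length $n-4k$, whose letters are read from the left to give the $x_i$ and from the right to give the $y_i$. For large $n$, outside an event of probability $n^{-3}$, the following holds: if $I_{j(n)}$ is defined and $\mathcal M_{j(n)}$ holds, then $I_{j(n)}$ is backward for $b_kz$.}

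\medskip
Extend $(g_i)$ to a two-sided independent sequence. At each site $i\in\Z$, carry out the construction with $x_s=g_{i+4k+s}$ and $y_s=g_{i+1-s}$, and call the resulting intervals $I_j(i)$. Say that $i$ is \emph{successful} if $g_{i+1}\cdots g_{i+4k}$ is the word $b_k$ and the event of Fact 1 occurs. This has positive probability.

Since $r_{j(d)}=O(\ln d)$, the intervals $I_{j(d)}(0)$ and $I_{j(d)}(d)$ depend on disjoint sets of letters when $d$ is large. By Fact 2, they are both defined and equal with probability $O(d^{-2})$, provided $H$ is large. So for some $d_0$ the following event has a positive probability $p_0$: the site $0$ is successful, and these two intervals do not coincide for any $d\ge d_0$.

By Birkhoff's theorem, almost surely $p_0n+o(n)$ sites of $[1,n]$ satisfy the translate of this event. Among them we keep $p_0n/d_0-o(n)$ sites which are $d_0$-separated and at distance more than $r_{j(n)}+4k$ from $1$ and $n$. If $i<i'$ are two of these, then $I_{j(d)}(i)\ne I_{j(d)}(i')$ for $d=i'-i$. As $j(d)\le j(n)$ and the intervals are nested, $I_{j(n)}(i)$ and $I_{j(n)}(i')$ have disjoint interiors.

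Finally, apply Fact 3 at every site, with $z=g_{i+4k+1}\cdots g_ng_1\cdots g_i$. By the Borel--Cantelli lemma, almost surely no exceptional event occurs for large $n$. At a site we have kept, $b_kz$ is a cyclic permutation of $w_n$, so $I_{j(n)}(i)$ is backward for $w_n$. Thus $\liminf N_n/n\ge p_0/d_0$, and the theorem holds with $\eta=4p_0/d_0$.

\medskip
We now prove the three facts.

\medskip
\noindent{\it Fact 1.} By (\ref{margin}) and the choice of $\epsilon$, the probability that $\mathcal M_j$ fails is exponentially small in $r_j$.

Condition on the first $r_{j-1}$ letters of both sequences. If $I_{j-1}$ is defined, it is then a fixed interval. Apply the second assertion of Lemma \ref{ld}, with $l=l_{j-1}$, to the remaining letters. Outside an event of probability $Cr_{j+1}^2e^{-cl_{j-1}}$, we get
\begin{equation}\label{growth}
\|X_s\|,\ \|Y_s\|\ \ge\ e^{-Kr_{j-1}}e^{\gamma(s-r_{j-1})}\ \ge\ e^{\gamma s/2}\quad\text{on }I_{j-1}
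\end{equation}
for $r_j\le s\le r_{j+1}$. By (\ref{step}) it follows that $|\psi_{r_{j+1}}-\psi_{r_j}|\le Ce^{-\gamma r_j}$ on $I_{j-1}$.

These bounds do not depend on $k$. Choose $r_0$ so large that $\mathcal D_0$ is nonempty, that $Ce^{-\gamma r_j}<e^{-\gamma r_j/2}$, and that the probabilities of all the exceptional events add up to less than $1/2$. The first $r_1$ letters take finitely many values. So we may choose $k$ such that the lifts of $\psi_{r_1}$ always drop by more than $\pi$ across $I_0$. Then $I_0$ is an $r_1$-descent.

Assume that no exceptional event occurs. If $I_{j-1}$ is an $r_j$-descent, then so is one of its subintervals in $\mathcal D_j$, because $\psi_{r_j}$ does not vanish at their ends. So $I_j$ is defined. On $I_j$ the function $\psi_{r_{j+1}}$ is closer to $\psi_{r_j}$ than the margin given by $\mathcal M_j$ at the ends, so $I_j$ is also an $r_{j+1}$-descent. We conclude by induction.

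\medskip
\noindent{\it Fact 2.} We may assume that $j$ is large. Put $l=l_j$. If $I_j=I$ then $\psi_{r_j}$ vanishes somewhere on $I$. The derivative of $\psi_l$ is bounded by $k+2e^{2Kl}$, so $\psi_l$ varies by $O(e^{-4Kl})$ on $I$. By the second assertion of Lemma \ref{ld} and (\ref{step}), we have $|\psi_{r_j}-\psi_l|\le Ce^{-2\gamma l}$ on $I$, outside an event of probability $Cr_j^2e^{-cl}$. In that case $|\psi_l|\le e^{-\gamma l/2}$ at the left end of $I$. By (\ref{margin}) this has probability at most $Ce^{-c_1l}$.

\medskip
\noindent{\it Fact 3.} Put $j=j(n)$ and $s_0:=n-4k-r_{j-1}$. Condition on the first and the last $r_{j-1}$ letters of $z$. As in Fact 1, the estimate (\ref{growth}) holds for all $r_j\le s\le s_0$, outside an event of probability $Cn^2e^{-cl_{j-1}}$. This is at most $n^{-3}$ if $H$ and $n$ are large. By (\ref{step}), the directions of $X_{s_0}$ and $Y_{s_0}$ are then within $Ce^{-\gamma r_j}$ of those of $X_{r_j}$ and $Y_{r_j}$.

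Let $\alpha\in I_j$ and $M:=A_\alpha(z)$. Let $u^\pm$ be the major axis of the image of the unit circle by $M^{\pm1}$. We have $X_{s_0}=Mv'$ for a vector $v'$ of norm at most $e^{Kr_{j-1}}$, so $\|Mv'\|\ge e^{\gamma n/3}\|v'\|$. Hence $\|M\|\ge e^{\gamma n/3}$ and, by (\ref{proj}), $\dist(X_{s_0},u^+)\le e^{-2\gamma n/3}$. In the same way $\dist(Y_{s_0},u^-)\le e^{-2\gamma n/3}$.

Write $M=R(\phi)S$. Then $u^-$ is the contracted eigendirection of $S$, and $u^+$ is the image by $R(\phi)$ of the orthogonal direction. Together with (\ref{block}), this gives
$$\phi_{b_kz}+\frac\pi2\equiv\arg u^+-\arg u^--k\alpha\equiv\psi_{r_j}+O(e^{-\gamma r_j})\pmod\pi$$
uniformly on $I_j$. This interval is an $r_j$-descent, with margin $e^{-\gamma r_j/2}$ at its ends. So the index is smaller at its right end than at its left end. At both ends we also have
$$|T_{b_kz}|\ge|\cos\phi_{b_kz}|\,\|M\|\ge\tfrac14e^{-\gamma r_j/2}e^{\gamma n/3}>2,$$
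because $r_j=O(\ln n)$. Hence $I_j$ is backward for $b_kz$.\qed

\begin{thebibliography}{99}

\bibitem{Ao} R. Aoun, {\it Transience of algebraic varieties in linear groups -- applications to generic Zariski density}, Ann. Inst. Fourier 63 (2013).

\bibitem{BB} G. Bassanelli, F. Berteloot, {\it Distribution of polynomials with cycles of a given multiplier}, Nagoya Math. J. 201 (2011).

\bibitem{BL} P. Bougerol, J. Lacroix, {\it Products of random matrices with applications to Schr\"odinger operators}, Birkh\"auser, 1985.

\bibitem{BG} J. Bourgain, A. Gamburd, {\it A spectral gap theorem in $SU(d)$}, J. Eur. Math. Soc. 14 (2012).

\bibitem{Br} E. Breuillard, {\it A non concentration estimate for random matrix products}, unpublished note.

\bibitem{CK} A. Champanerkar, I. Kofman, {\it On the Mahler measure of Jones polynomials under twisting}, Algebr. Geom. Topol. 5 (2005).

\bibitem{De} P. Dehornoy, {\it On the zeroes of the Alexander polynomial of a Lorenz knot}, Ann. Inst. Fourier 65 (2015).

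\bibitem{DD} B. Deroin, R. Dujardin, {\it Random walks, Kleinian groups, and bifurcation currents}, Invent. Math. 190 (2012).

\bibitem{DG} Y. Derriennic, Y. Guivarc'h, {\it Th\'eor\`eme de renouvellement pour les groupes non moyennables}, C. R. Acad. Sci. Paris 277 (1973).

\bibitem{DT} N. Dunfield, G. Tiozzo, {\it Roots of Alexander polynomials of random positive $3$-braids}, arXiv:2402.06771.

\bibitem{Fu} H. Furstenberg, {\it Noncommuting random products}, Trans. Amer. Math. Soc. 108 (1963).

\bibitem{GG} J.-M. Gambaudo, \'E. Ghys, {\it Braids and signatures}, Bull. Soc. Math. France 133 (2005).

\bibitem{GK} A. Gorodetski, V. Kleptsyn, {\it Parametric Furstenberg theorem on random products of $SL(2,\R)$ matrices}, Adv. Math. 378 (2021).

\bibitem{Ho} L. H\"ormander, {\it The analysis of linear partial differential operators I}, Springer, 1983.

\bibitem{Jo} V. F. R. Jones, {\it Hecke algebra representations of braid groups and link polynomials}, Ann. of Math. 126 (1987).

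\bibitem{KR} V. Kaloshin, I. Rodnianski, {\it Diophantine properties of elements of $SO(3)$}, Geom. Funct. Anal. 11 (2001).

\bibitem{KT} C. Kassel, V. Turaev, {\it Braid groups}, Springer, 2008.

\bibitem{MM} J. Mairesse, F. Math\'eus, {\it Randomly growing braid on three strands and the manta ray}, Ann. Appl. Probab. 17 (2007).

\bibitem{Ma} A. Mathas, {\it Iwahori--Hecke algebras and Schur algebras of the symmetric group}, Amer. Math. Soc., 1999.

\end{thebibliography}

\end{document}
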